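\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\F{\mathbb{F}}
\def\Pr{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Finite simple groups of Lie type as random expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A finite graph is an {\bf $\eps$-expander} if every set $A$ of at most half of its vertices has at least $\eps|A|$ neighbours outside $A$. For a tuple $S$ in a finite group $G$, the Cayley graph $Cay(G;S)$ joins $g$ to $x^{\pm1}g$ for each $x$ in $S$.

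Lubotzky \cite{Lu}, building on Kassabov \cite{K1} and Nikolov \cite{N}, found constants $k$ and $\eps>0$ such that every finite simple group of Lie type, other than a Suzuki group, has $k$ generators giving an $\eps$-expander. Our main result is that almost every choice of generators will do, whatever the rank and the field.

\begin{thm}\label{main}
There are absolute constants $k\in\mathbb N$ and $\eps>0$ with the following property. If $G$ is a finite simple group of Lie type and $S$ consists of $k$ independent uniformly random elements of $G$, then $Cay(G;S)$ is an $\eps$-expander with probability tending to $1$ as $|G|\to\infty$.
\end{thm}

In particular, the diameter of this graph and the mixing time of its lazy random walk are $O(\log|G|)$, which is the optimal order.

In bounded rank, Theorem \ref{main} is due to Breuillard, Green, Guralnick and Tao \cite{BGGT}, following Bourgain and Gamburd \cite{BG}. They need only $k=2$, but their $\eps$ depends on the rank. The same is true of the recent refinements of Becker and Breuillard \cite{BB}. In unbounded rank, as far as we know, the best bound for expansion was that of Alon and Roichman \cite{AR}, which takes $O(\log |G|)$ random elements. Eberhard and Jezernik \cite{EJ} proved that $q^C$ random elements of a classical group of large dimension $n$ over $\F_q$ give diameter at most $q^2n^C$. They also proved expansion of the Schreier graphs on short tuples of vectors, again with a number of generators that grows with $q$. One cannot replace ``almost every'' by ``every'' generating set \cite{So}.

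The existence statement of \cite{Lu} is now known for all non-abelian finite simple groups, by \cite{K2,KLN,BGT}, with a large value of $k$. Our second result brings $k$ down to its least possible value.

\begin{thm}\label{pairs}
There is $\eps>0$ such that every non-abelian finite simple group $G$ has two generators $x,y$ for which $Cay(G;(x,y))$ is an $\eps$-expander.
\end{thm}

For the alternating groups this answers a question recorded in \cite[\S1]{BGGT}. Caprace and Kassabov \cite{CK} had found such pairs for a sparse sequence of degrees.

The natural common strengthening of the two theorems is that a \emph{random pair} expands uniformly in every non-abelian finite simple group. We do not prove this. Our $k$ in Theorem \ref{main} is large, and random generators of the alternating groups are not covered (see Remark \ref{short}).

The new case of Theorem \ref{main} is the following. The gap of a tuple is defined in \S2.

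\begin{thm}\label{classical}
There are absolute constants $k,n_0$ and $\eps>0$ such that, if $G$ is a quasisimple classical group with natural module $\F_q^n$ and $n\ge n_0$, then a uniformly random $k$-tuple of $G$ has gap at least $\eps$ with probability $1-O((2^nq)^{-1/160})$.
\end{thm}

The proof uses no automorphic forms, property $(T)$ or product theorems. Its one deep ingredient is the character bound of Larsen and Tiep \cite{LT}.

In \S2 we show that it suffices to prove that, in each irreducible representation of dimension $d$, at most $d^{1-\alpha}$ eigenvalues of the Laplacian are small. In \S3 we prove this for $d\le q^n$.

The main idea is in \S4. We compare two generating tuples whose last entries $c,c'$ differ by a matrix of small rank. If both tuples had many almost invariant vectors, then so would the combined tuple in $G\times G$. But the two values of a random word differ by a product of conjugates of $(c^{-1}c')^{\pm1}$, and this product is very likely to have large support. So one of the two tuples is good, and it follows that almost all tuples are. Conjugates of an element of small support were used in \cite{HSZ,EJ}, where that element has to be produced as a long word. Here it is never written as a word.

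Theorem \ref{pairs} is proved in \S5.

\section{Representation theoretic preliminaries}

All representations are unitary and finite dimensional. For a tuple $S=(x_1,\dots,x_r)$ in a finite group $G$ put
\[
\Delta_S=\sum_i(2-x_i-x_i^{-1}),\qquad\text{so that}\qquad
\langle\pi(\Delta_S)v,v\rangle=\sum_i\|\pi(x_i)v-v\|^2 .
\]
The {\bf gap} of $S$ is the least eigenvalue of $\pi(\Delta_S)$ over all non-trivial irreducible $\pi$. It does not decrease when elements are added to $S$, or on passing to a quotient of $G$. If the gap is at least $\eps$, then testing on the function $1_A-|A|/|G|$ shows that $Cay(G;S)$ is an $\eps/4r$-expander.

Let $\mu(\pi,S,\eps)$ be the \emph{proportion} of the eigenvalues of $\pi(\Delta_S)$ that are at most $\eps$. For $t>0$,
\begin{equation}\label{heat}
e^{-\eps t}\mu(\pi,S,\eps)\le\frac{\tr e^{-t\pi(\Delta_S)}}{\dim\pi}\le\mu(\pi,S,\eps)+e^{-\eps t}.
\end{equation}
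The element $e^{-t\Delta_S}$ of the group algebra is a probability measure on $G$, the law of a continuous time random walk. We will use the Golden--Thompson inequality in the following form \cite[\S IX.3]{Bh}: for Hermitian $A,B$ and an integer $m\ge1$,
\begin{equation}\label{GT}
\tr e^{m(A+B)}\le\tr\,(e^Ae^B)^m .
\end{equation}

\begin{prop}\label{basic}
{\rm (i)} If $T$ consists of $j$ words of length at most $L$ in $S$, then $\mu(\pi,S,\eps/jL^2)\le\mu(\pi,T,\eps)$.

{\rm (ii)} Let $S=(x_i)$ and $S'=(x_i')$ be $r$-tuples in $G$, and let $S\times S'$ be the $r$-tuple $((x_i,x_i'))$ in $G\times G$. Then
\[
\mu(\pi\boxtimes\pi',S\times S',4\eps)\ge\mu(\pi,S,\eps)\,\mu(\pi',S',\eps).
\]
\end{prop}

\begin{proof}
By the triangle inequality $\Delta_T\le jL^2\Delta_S$ in every representation, which gives (i). For unitaries $U,U'$ we have
\[
\|(1-U\otimes U')v\|^2\le2\|((1-U)\otimes1)v\|^2+2\|(1\otimes(1-U'))v\|^2 .
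\]
So the quadratic form of $\Delta_{S\times S'}$ is at most $4\eps\|v\|^2$ on the tensor product of the two spectral subspaces for $[0,\eps]$. Now (ii) follows from the min-max principle.
\end{proof}

Part (ii) is an analogue of the comparison between return probabilities on a group and on a subgroup \cite{PS}.

From here to the end of \S4, $G$ is one of the groups $SL_n(q)$, $SU_n(\sqrt q)$, $Sp_n(q)$, $\Omega_n^{(\pm)}(q)$ (with $q$ odd if $n$ is odd), acting on $V=\F_q^n$. We assume that $n$ exceeds a suitable absolute constant. Implied constants are absolute, logarithms are natural, and
\[
\eta=(2^nq)^{-1/160}.
\]
Note that $q^{-n/80}\le\eta$.

The {\bf support} of $g\in G$ is $\supp g=\min_{\lambda\in\overline\F_q}\rk(g-\lambda)$. It satisfies $\supp(gh^{-1})\le\supp g+\supp h$. If $\rk(g-1)\le n/2$, then $\supp g=\rk(g-1)$. If $\supp g<n/2$, then the minimizing $\lambda$ is unique, and so lies in $\F_q$. We need five known facts.

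\begin{itemize}
\item[(C1)] Every non-trivial irreducible representation of $G$ has dimension at least $q^{n/3}$ \cite{LS} and at most $|G|^{1/2}\le q^{n^2/2}$. There are at most $28q^n$ of them \cite{FG}.
\item[(C2)] There is an absolute $0<\sigma\le1$ such that $|\chi(g)|/\chi(1)\le\chi(1)^{-\sigma\supp(g)/n}$ for every irreducible character $\chi$ and every $g\in G$ \cite[Theorem A and \S5]{LT}.
\item[(C3)] If $D\le V$ has dimension $j\le n/4$ and $v\notin D$, then the orbit of $v$ under the pointwise stabilizer of $D$ has size at least $q^{n-j-3}$. (The bound in \cite[\S2]{LT} is $q^{n-j-2}$, with $SO$ in place of $\Omega$ for odd $q$. Passing to $\Omega$ costs at most a factor $2$.)
\item[(C4)] If $v\ne0$, $K\le V$ has codimension $R\le n/4$, and $h\in G$ is uniform, then $\Pr(hv\in K)\le4q^{-R}$. Indeed, $G$ is transitive on the non-zero vectors of a given norm. A subspace of codimension $R$ contains $q^{n-R}/q_0\pm q^{n/2}$ vectors of that norm, where $q_0\in\{1,\sqrt q,q\}$ is the number of possible norms \cite[\S2]{EJ}.
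\item[(C5)] $G$ contains $SL_{n'}(q)$, where $n'=\lfloor n/2\rfloor-1$. It acts naturally on one subspace of $V$, by the dual (or conjugate dual) action on a second, and trivially on a complement. This embedding doubles $\rk(y-1)$.
\end{itemize}

The next proposition turns a power saving into a gap. Its proof is the argument of Ahlswede and Winter \cite{AW}, which was applied to the Alon--Roichman theorem in \cite{LR}.

\begin{prop}\label{amplify}
Let $\mathcal X$ be a set of non-trivial irreducible representations of $G$, and let $\eps>0$ and $0<\alpha\le1$. Suppose that, with probability at least $1-p$, a uniformly random $r$-tuple $S$ satisfies
\begin{equation}\label{saving}
\mu(\pi,S,\eps)\le(\dim\pi)^{-\alpha}\quad\text{for all }\pi\in\mathcal X .
\end{equation}
Put $N=\lceil8/\alpha\rceil$. Then, with probability at least $1-Np-28\cdot2^Nq^{-n}$, a uniformly random $Nr$-tuple $T$ satisfies $\pi(\Delta_T)\ge\eps$ for all $\pi\in\mathcal X$.
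\end{prop}

\begin{proof}
We may take $T$ to be the concatenation of the tuples $g_iS_ig_i^{-1}$, $1\le i\le N$, where the $S_i$ and $g_i$ are uniform and independent. With probability at least $1-Np$, all the $S_i$ satisfy \eqref{saving}. Fix such $S_i$.

Let $\pi\in\mathcal X$ have dimension $d$, and let $t=(\alpha\log d)/\eps$. By Schur's lemma and \eqref{heat}, the average over $g_i$ of $\pi(g_ie^{-t\Delta_{S_i}}g_i^{-1})$ is a scalar, of size at most $2d^{-\alpha}$. Use \eqref{GT} with $m=1$ to split off the tuples one at a time, averaging over the corresponding $g_i$ each time. This gives
\[
\E\tr e^{-t\pi(\Delta_T)}\le d\,(2d^{-\alpha})^N .
\]
So $\pi(\Delta_T)$ has an eigenvalue below $\eps$ with probability at most $2^Nd^{1+\alpha-\alpha N}\le2^Nd^{-6}$. Sum over $\pi$, using (C1).
\end{proof}

\section{Representations of small dimension}

In this section we show that boundedly many random elements have a uniform gap in all non-trivial irreducible representations of dimension at most $q^n$. The first lemma is a version, with constants, of the trajectory argument of \cite[\S\S3--4]{EJ}.

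\begin{lem}\label{traj}
Let $g_1,g_2\in G$ be uniform and independent. Consider a word
\[
w=h_Lz_Lh_{L-1}\cdots z_1h_0,\qquad1\le L\le n/4,
\]
with letters $z_i\in\{g_1^{\pm1},g_2^{\pm1}\}$ and fixed elements $h_i\in G$. Let $\nu\le n$, and suppose that $\supp h_i\ge\nu$ whenever the letter $z_{i+1}$ is the inverse of the letter $z_i$. Then, for $\nu'<n/2$,
\[
\Pr(\supp w\le\nu')\le(L+1)\,q^{3L+4+\nu'-\nu}.
\]
\end{lem}

\begin{proof}
Let $y_0\in V$ be uniform. Reveal in turn the vectors $p_i=h_{i-1}y_{i-1}$ and $y_i=z_ip_i$. Let $E_i$ be the span of $y_0,p_1,y_1,\dots,p_i$, so that $\dim E_i\le2L$.

Before step $i$, the letter $z_i$ is known on the span $D_i$ of the $p_j$ with $z_j=z_i$ and the $y_j$ with $z_j=z_i^{-1}$, where $j<i$. Call step $i$ \emph{free} if $p_i\notin D_i$. Given the past, $z_i$ is uniform on a coset of the pointwise stabilizer of $D_i$. So at a free step, by (C3), $y_i$ takes each value with conditional probability at most $q^{L+3-n}$.

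Say that step $i$ \emph{fails} if $h_iy_i\in E_i$, or if $z_{i+1}=z_i^{-1}$ and $h_iy_i\in E_i+\F_qy_i$. In the second case $(h_i-\lambda)y_i\in E_i$ for some $\lambda\in\F_q$. So at most $q^{2L+1+n-\nu}$ values of $y_i$ cause failure, and a free step fails with conditional probability at most $q^{3L+4-\nu}$.

The first step is free unless $y_0=0$. If step $i<L$ does not fail, then step $i+1$ is free. If step $L$ does not fail, then $wy_0\notin\F_qy_0$. Hence
\[
\Pr(wy_0\in\F_qy_0)\le(L+1)q^{3L+4-\nu}.
\]
On the other hand, if $\supp w\le\nu'$, then $wy_0\in\F_qy_0$ for a proportion at least $q^{-\nu'}$ of the vectors $y_0$.
\end{proof}

Put $\ell=200+\lceil(\log q)/20\rceil$.

\begin{lem}\label{girth}
Let $a,b\in G$ be uniform and independent. With probability $1-O(\eta)$, every non-trivial reduced word in $a,b$ of length at most $2\ell$ has support at least $n/10$.
\end{lem}

\begin{proof}
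There are at most $2\cdot3^{2\ell}=O(q^{0.11})$ such words.

Suppose first that $\log q\le n$. Apply Lemma \ref{traj} with all $h_i=1$, $\nu=n$ and $L\le402+n/10$. Each word has support below $n/10$ with probability at most $q^{-n/2}$, and a union bound finishes this case.

Now suppose that $\log q>n$. As in the girth estimates of \cite{GHSSV}, we count zeros of a polynomial. Let $\F_0$ be $\F_{\sqrt q}$ in the unitary case and $\F_q$ otherwise. By (C5) there is a matrix $N$ with $N^2=0$ and of rank $R=2\lceil n/20\rceil$ such that $\tau(\xi)=1+\xi N\in G$ for all $\xi\in\F_0$. Write
\[
a=a_1\tau(\xi)a_2,\qquad b=b_1\tau(\xi)b_2,
\]
with $a_1,a_2,b_1,b_2\in G$ and $\xi\in\F_0$ uniform and independent.

A reduced word of length $j\ge1$ in $a,b$ takes the form
\[
w(\xi)=h_0\tau(\pm\xi)h_1\cdots\tau(\pm\xi)h_j .
\]
Each of $h_1,\dots,h_{j-1}$ is one of twelve products, such as $a_2b_1$ or $a_2b_2^{-1}$, involving two different variables. Each of these products $h$ is uniform in $G$. By (C4) and a union bound over the lines of $\im N$, we have $h(\im N)\cap\ker N=0$ for all twelve, with probability $1-O(1/q)$.

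Assume this. Then the coefficient $M=\pm h_0Nh_1\cdots Nh_j$ of $\xi^j$ has rank $R$. Choose a subspace $E$ of dimension $R$ meeting both $\ker M$ and $\im M$ trivially. The map $E\to V/E$ induced by $M$ is injective. So some $R\times R$ minor of the map $E\to V/E$ induced by $w(\xi)$ is a non-zero polynomial in $\xi$, of degree at most $2\ell R$.

This last map is unchanged when a scalar is subtracted from $w(\xi)$. Hence $\supp w(\xi)\ge R$ wherever the minor does not vanish. The total probability of failure is
\[
O(q^{-1}+q^{0.11}\ell n\,q^{-1/2})=O(q^{-1/4}),
\]
which is $O(\eta)$ because $q>2^n$.
\end{proof}

Lemma \ref{girth} says nothing about longer words in $a,b$, so we must not let them arise through cancellation. The next lemma allows us to delete the identity term from a random walk, in the spirit of the passage to non-backtracking walks on a graph.

\begin{lem}\label{inertia}
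Let $0<\delta\le1$ and $0<\kappa\le\delta^3/10$. Let $A,B$ be Hermitian matrices with $A\ge-\kappa$ and $\|B\|\le1$. Let $W$ be contained in the spectral subspace of $A$ for $[\delta,\infty)$, and suppose that $\langle Bw,w\rangle\ge\delta\|w\|^2$ on $W$. Then $AB$ has at least $\dim W$ eigenvalues in $[\delta^2/4,\infty)$, counted with multiplicity.
\end{lem}

\begin{proof}
Adding a small positive scalar to $A$ and passing to the limit, we may assume that $A$ is invertible. Let $W_-$ be its negative spectral subspace, and put $M(z)=B-zA^{-1}$. For large $z$, the Hermitian matrix $M(z)$ has exactly $\dim W_-$ positive eigenvalues.

For $z_0=\delta^2/4$, $x\in W_-$ and $w\in W$ we have
\[
\langle M(z_0)(x+w),x+w\rangle\ge\frac{3\delta}4\|w\|^2-2\|w\|\,\|x\|+\Big(\frac{z_0}\kappa-1\Big)\|x\|^2 .
\]
Since $z_0/\kappa-1\ge3/(2\delta)$, this form is positive definite. So $M(z_0)$ has at least $\dim W_-+\dim W$ positive eigenvalues.

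As $z$ increases from $z_0$, the number of positive eigenvalues changes only at points where $M(z)$ is singular. At such a point it changes by at most $\dim\ker M(z)=\dim\ker(AB-z)$. The lemma follows.
\end{proof}

\begin{prop}\label{triple}
There are absolute constants $\eps_1,\alpha_1>0$ such that, with probability $1-O(\eta)$, a uniformly random triple $S=(a,b,g)$ satisfies $\mu(\pi,S,\eps_1)\le q^{-\alpha_1n}$ for all non-trivial irreducible $\pi$.
\end{prop}

\begin{proof}
Fix $a,b$ satisfying the conclusion of Lemma \ref{girth}. Put $\Delta=\Delta_{(a,b)}$ and $\Delta'=g\Delta g^{-1}$, so that $0\le\Delta,\Delta'\le8$.

In the group algebra of the free group on $a,b$, the element $Q=(1-\Delta/8)^\ell$ is a probability measure on words of length at most $\ell$. The adjacency operator of the $4$-regular tree has norm $2\sqrt3$. So every coefficient of $Q$ is at most $\rho^\ell$, where $\rho=0.94$. Let $\kappa$ be the coefficient of the identity. For a non-trivial irreducible $\pi$ with character $\chi$, put
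\[
A=\pi(Q)-\kappa,\qquad B=\pi(g)A\pi(g)^{-1}.
\]
Then $A\ge-\kappa$ and $\|B\|\le1$.

\smallskip
\emph{Eigenvalues of $AB$.} Define $\eps>0$ by $1-4\sqrt\eps=\rho^{1/10}$. Let $W_0$ be the spectral subspace of $\pi(\Delta+\Delta')$ for $[0,\eps]$. Let $P$ be the spectral projection of $\pi(\Delta)$ for $[0,\sqrt\eps]$. For a unit vector $w\in W_0$ we have $\|w-Pw\|^2\le\sqrt\eps\le1/2$, and so
\[
\|\pi(\Delta')^{1/2}Pw\|\le\sqrt\eps+\sqrt8\,\eps^{1/4}\le4\eps^{1/4}.
\]
Thus $W=PW_0$ has the same dimension as $W_0$, and $\langle\pi(\Delta')y,y\rangle\le32\sqrt\eps$ for unit vectors $y\in W$. By Jensen's inequality, $\langle By,y\rangle\ge\rho^{\ell/10}-\kappa$. Also $A\ge\rho^{\ell/10}-\kappa$ on the range of $P$.

Take $\delta=\rho^{\ell/10}/2$. Since $\ell\ge200$, we have $\kappa\le\rho^\ell\le\delta^3/10$ and $\delta^2/4\ge\rho^{\ell/2}$. By Lemma \ref{inertia}, $AB$ has at least $\dim W_0$ eigenvalues that are at least $\rho^{\ell/2}$. The squared moduli of the eigenvalues of a matrix sum to at most its squared Hilbert--Schmidt norm. Hence, for every $L\ge1$,
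\begin{equation}\label{HS}
\rho^{\ell L}\dim W_0\le\|(AB)^L\|_{HS}^2=\sum_{w,w'}p(w)p(w')\chi(ww'^{-1}).
\end{equation}
Here $w$ and $w'$ run over the formal words
\[
u_1gu_2g^{-1}\cdots u_{2L-1}gu_{2L}g^{-1},
\]
in which the $u_i$ are non-trivial reduced words in $a,b$ of length at most $\ell$, and $p(w)=\prod_iQ(u_i)$. Note that $\sum p(w)\le1$ and $p(w)\le\rho^{2\ell L}$.

\smallskip
\emph{The character sum.} Take $\beta=\sigma/4000$ and $L=\lfloor\beta n\rfloor$. If $w\ne w'$, there are two possibilities for the reduced form of $ww'^{-1}$. It may be a non-trivial word in $a,b$ of length at most $2\ell$. Otherwise it has at most $4L$ letters $g^{\pm1}$, and consecutive ones are separated by such words. In the first case its support is at least $n/10$. In the second we apply Lemma \ref{traj} with $\nu=n/10$. In both cases
\[
\Pr_g\big(\supp(ww'^{-1})\le n/20\big)\le q^{-n/40}.
\]
By Markov's inequality, for all but a proportion $q^{-n/80}$ of the elements $g$, the pairs $w\ne w'$ with $\supp(ww'^{-1})\le n/20$ have total weight at most $q^{-n/80}$. This condition on $g$ does not depend on $\pi$. The other pairs $w\ne w'$ have $|\chi(ww'^{-1})|/\chi(1)\le q^{-\sigma n/60}$, by (C1) and (C2). For such $g$, therefore, \eqref{HS} gives
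\[
\rho^{\ell L}\,\frac{\dim W_0}{\dim\pi}\le\rho^{2\ell L}+2q^{-\sigma n/80}\le3\rho^{2\ell L}.
\]
The last step holds because $\ell\le300\log q$, so that $\rho^{2\ell L}\ge q^{-38\beta n}$.

Since $\ell\ge(\log q)/20$, we conclude that
\[
\dim W_0/\dim\pi\le3q^{-0.003L}\le q^{-\beta n/1000}.
\]
Finally, $\Delta+\Delta'$ is the Laplacian of four words of length at most $3$ in $S$. By Proposition \ref{basic}(i) we may take $\eps_1=\eps/36$ and $\alpha_1=\beta/1000$.
\end{proof}

\begin{cor}\label{escape}
There are absolute constants $r\in\mathbb N$ and $\gamma>0$ such that, with probability $1-O(\eta)$, a uniformly random $r$-tuple $S$ has the following property. Let $t_0=(n\log q)/\gamma$, and let $u\in G$ have law $e^{-t_0\Delta_S}$. Then
\begin{equation}\label{esc}
\Pr(uT\cap B\ne0)\le q^{-n/3}
\end{equation}
for all subspaces $T,B$ of $V$, or of $V^*$, with $\dim T+\dim B\le n/2$.
\end{cor}

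\begin{proof}
Let $\mathcal X$ be the set of non-trivial irreducible representations of dimension at most $q^n$. By Propositions \ref{triple} and \ref{amplify}, with probability $1-O(\eta)$ we have $\pi(\Delta_S)\ge\gamma$ for all $\pi\in\mathcal X$, where $\gamma=\eps_1$ and $r=3\lceil8/\alpha_1\rceil$.

The set $\mathcal X$ contains every non-trivial constituent of the permutation representations on $V$ and $V^*$. An orbit of non-zero vectors has size at least $q^{n-3}$, by (C3). The same holds in $V^*$, which is isomorphic to $V$ as a $G$-set unless $G=SL_n(q)$, where the action on non-zero vectors is transitive. So for non-zero $v,v'$,
\[
\Pr(uv=v')\le q^{3-n}+e^{-\gamma t_0}\le q^{4-n}.
\]
Sum over $v\in T$ and $v'\in B$.
\end{proof}

\section{Comparing two tuples: proof of Theorem \ref{classical}}

Fix an $r$-tuple $S$ with the property in Corollary \ref{escape}. For $c\in G$, let $S_c$ be the concatenation of $S$ and $cSc^{-1}$. For an integer $1\le m\le n/16$, put $R_m=\lfloor n/(16m)\rfloor$.

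\begin{lem}\label{growth}
Let $c,c'\in G$ satisfy $\rk(c^{-1}c'-1)=2R_m$. Let $u_1,\dots,u_{2m}$ be independent with law $e^{-t_0\Delta_S}$, and put
\begin{align*}
X&=u_1\,c\,u_2\,c^{-1}\cdots u_{2m-1}\,c\,u_{2m}\,c^{-1},\\
X'&=u_1\,c'u_2\,c'^{-1}\cdots u_{2m-1}\,c'u_{2m}\,c'^{-1}.
\end{align*}
With probability at least $1-q^{-mn/8}$, one of $X,X'$ has support at least $n/32$.
\end{lem}

\begin{proof}
Write $R=R_m$ and $e_j=(-1)^{j+1}$. Define
\[
X_j=X_{j-1}u_jc^{e_j},\qquad X'_j=X'_{j-1}u_jc'^{\,e_j},\qquad X_0=X_0'=1,
\]
and put $D_j=X_j'X_j^{-1}$. Then $D_j=D_{j-1}y_j$, where
\[
y_j=(X_{j-1}u_j)\,\tau_j\,(X_{j-1}u_j)^{-1},\qquad\tau_j=c'^{\,e_j}c^{-e_j}.
\]
Each $\tau_j$ is a fixed conjugate of $(c^{-1}c')^{\pm1}$, so $\rk(y_j-1)=2R$. Thus $\rk(D_j-1)$ changes by at most $2R$ at each step, and it is at most $2Rj\le n/4$.

We have
\[
\rk(D_j-1)=\rk\big((D_{j-1}-1)-(y_j^{-1}-1)\big).
\]
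The rank of a difference of two matrices is the sum of their ranks if their images meet trivially and the images of their transposes meet trivially. Call step $j$ \emph{good} if both conditions hold here. The first condition reads
\[
u_j\im(\tau_j^{-1}-1)\ \cap\ X_{j-1}^{-1}\im(D_{j-1}-1)=0 ,
\]
and the second is the analogous condition in $V^*$. The elements $X_{j-1}$ and $D_{j-1}$ depend only on $u_1,\dots,u_{j-1}$. So by \eqref{esc}, given the past, step $j$ is good with probability at least $1-2q^{-n/3}$.

The probability that more than $m/2$ of the $2m$ steps are not good is therefore at most
\[
2^{2m}(2q^{-n/3})^{m/2}\le q^{-mn/8}.
\]
Outside this event, $\rk(D_{2m}-1)\ge2R(2m-m)\ge n/16$. This rank is at most $n/4$, so it equals the support of $D_{2m}=X'X^{-1}$. The lemma follows from the subadditivity of support.
\end{proof}

\begin{prop}\label{key}
Let $\eps_2=\gamma\sigma/800$ and $\alpha_2=\sigma/6400$. For all but a proportion $nq^{-n/4}$ of the elements $c\in G$, we have $\mu(\pi,S_c,\eps_2)\le(\dim\pi)^{-\alpha_2}$ for all non-trivial irreducible $\pi$.
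\end{prop}

\begin{proof}
For $1\le m\le n/16$, let $\mathcal X_m$ be the set of irreducible $\pi$ with
\[
q^{mn/3}\le\dim\pi\le q^{16mn}.
\]
By (C1) these sets cover all the non-trivial irreducible representations. Call $c$ \emph{$m$-bad} if $\mu(\pi,S_c,\eps_2)>q^{-\sigma mn/400}$ for some $\pi\in\mathcal X_m$. An element that is not $m$-bad for any $m$ satisfies the conclusion. So it suffices to show that the proportion of $m$-bad elements is at most $q^{-n/4}$.

We claim that \emph{if $\rk(c^{-1}c'-1)=2R_m$, then $c$ and $c'$ are not both $m$-bad.}

Let $\pi,\pi'\in\mathcal X_m$ have characters $\chi,\chi'$. The Laplacian of the tuple $S_c\times S_{c'}$ in $G\times G$ is $\Delta_1+\Delta_2$, where
\[
\Delta_1=\Delta_{S\times S},\qquad\Delta_2=(c,c')\Delta_1(c,c')^{-1}.
\]
The measure $e^{-t_0\Delta_1}$ is the law of $(u,u)$, where $u$ has law $e^{-t_0\Delta_S}$. Hence $(e^{-t_0\Delta_1}e^{-t_0\Delta_2})^m$ is the law of the pair $(X,X')$ of Lemma \ref{growth}. Taking traces in $\pi\boxtimes\pi'$, and using \eqref{GT}, Lemma \ref{growth} and (C2), we get
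\[
\frac{\tr e^{-mt_0(\Delta_1+\Delta_2)}}{\chi(1)\chi'(1)}
\le\E\,\frac{|\chi(X)\chi'(X')|}{\chi(1)\chi'(1)}
\le q^{-mn/8}+q^{-\sigma mn/96}.
\]
Now $e^{4\eps_2mt_0}=q^{\sigma mn/200}$. So Proposition \ref{basic}(ii) and \eqref{heat} give
\[
\mu(\pi,S_c,\eps_2)\,\mu(\pi',S_{c'},\eps_2)\le2q^{\sigma mn/200-\sigma mn/96}\le q^{-\sigma mn/200}.
\]
This proves the claim.

It remains to find a subgroup $U\le G$ of order at least $q^{n/4}$ in which every $\tau\ne1$ has $\rk(\tau-1)=2R_m$. By the claim, each coset $cU$ then contains at most one $m$-bad element.

Write $R=R_m$ and $j=\lfloor n'/R\rfloor-1$, with $n'$ as in (C5). Decompose $\F_q^{n'}=Y_1\oplus Y_2\oplus Y_3$, identifying $Y_1$ with $\F_{q^R}$ and $Y_2$ with $\F_{q^R}^{\,j}$. Let $U$ consist of the maps $1+\varphi$, where $\varphi:Y_2\to Y_1$ is $\F_{q^R}$-linear and is extended by zero on $Y_1\oplus Y_3$. Every non-zero $\varphi$ is onto $Y_1$, so it has rank $R$ over $\F_q$. By (C5) the corresponding $\tau\in G$ has $\rk(\tau-1)=2R$. Finally $|U|=q^{Rj}$, and $Rj\ge n'-2R\ge n/4$.
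\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
The tuple $S_c$ consists of $2r$ words of length at most $3$ in the $(r+1)$-tuple $(S,c)$. We combine Corollary \ref{escape}, Proposition \ref{key} and Proposition \ref{basic}(i). They show that, with probability $1-O(\eta)$, a uniformly random $(r+1)$-tuple satisfies \eqref{saving} for all non-trivial irreducible representations, with $\eps=\eps_2/18r$ and $\alpha=\alpha_2$. Proposition \ref{amplify} now gives the theorem, with $k=(r+1)\lceil8/\alpha_2\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A finite simple group of Lie type of large enough rank is a quotient of a group covered by Theorem \ref{classical}. Uniform elements map to uniform elements, and $\eta\to0$ as the order of the group grows.

The remaining groups have bounded rank. For these, \cite[Theorem 1.2]{BGGT} states that a random pair has gap bounded away from zero with probability at least $1-C|G|^{-\delta}$, where all the constants depend only on the rank. Apply this to the first two entries of $S$.
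\end{proof}

\begin{remark}\label{short}
The proof needs independent copies of a tuple in Proposition \ref{amplify}. It also needs a tuple $S$ that stays fixed while $c$ varies. For both reasons it does not reach random pairs.

For $\Alt(n)$ there are two further obstacles. First, a quarter of the points is not an exponentially small part of the whole, so there is no direct analogue of \eqref{esc}. Second, (C2) fails for a permutation that fixes half of the points.
\end{remark}

\section{Two generators: proof of Theorem \ref{pairs}}

Large groups of Lie type of bounded rank are covered by \cite{BGGT}. Any finite list of simple groups is harmless, since all finite simple groups are $2$-generated. So let $G$ be a quasisimple classical group or $\Alt(n)$, with $n$ large. We find an expanding pair for $\bar G=G/Z(G)$. The method is to hide many generators in one, as in the embedding theorem of B.~H.~and H.~Neumann \cite{NN}.

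By Theorem \ref{classical} and \cite{K2}, there are $k$ and $\eps>0$ such that every classical or alternating group of large enough degree has a $k$-tuple with gap at least $\eps$. Put $M=3(2^{2k+1}+1)$, and write
\[
V=V_0\perp V_1\perp\dots\perp V_M .
\]
Here $V_1,\dots,V_M$ are isometric sums of hyperbolic planes and $\dim V_0\le2M$. In the linear case, read this as a direct sum with $V_1,\dots,V_M$ of equal dimension. For $\Alt(n)$, read it as a partition of the points with $V_1,\dots,V_M$ of equal size and $2\le|V_0|\le M+1$. In these two cases ``isometry'' means linear bijection and bijection, respectively.

For distinct $i,j,l$, let $G_{ijl}\le G$ be the quasisimple classical (or alternating) group of $V_i\perp V_j\perp V_l$, acting trivially on the other summands.

Write $V_M=V_0'\perp V_M'$ with $V_0'\cong V_0$. Choose an isometry $y$ of $V$ with
\[
yV_i=V_{i+1}\ \ (1\le i<M),\qquad yV_0'=V_0,\qquad y(V_0\perp V_M')=V_1 .
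\]
After composing $y$ with a suitable isometry of $V_1$, we may assume that $y\in G$.

Let $H=G_{p,p+1,p+2}$, where $p=3\cdot2^{2k}+1$. The groups $H_i=y^{3i}Hy^{-3i}$, for $|i|\le2^{2k}$, act on disjoint triples of summands, so they generate their direct product.

Take a $k$-tuple $(s_1,\dots,s_k)$ in $H$ with gap at least $\eps$. With finitely many exceptional groups, every element of a finite quasisimple group is a commutator \cite{LOST}. So $s_i=[x_{2i-1},x_{2i}]$ for some $x_1,\dots,x_{2k}\in H$. Put
\[
x=\prod_{i=1}^{2k}y^{3\cdot2^i}x_i\,y^{-3\cdot2^i},\qquad x^{(j)}=y^{-3\cdot2^j}x\,y^{3\cdot2^j}\quad(1\le j\le2k).
\]
The components of $x^{(j)}$ lie in the groups $H_{2^i-2^j}$, and its component in $H_0=H$ is $x_j$. For $j\ne j'$, the equation $2^i-2^j=2^{i'}-2^{j'}$ forces $i=j$ and $i'=j'$. So $H_0$ is the only factor that $x^{(j)}$ and $x^{(j')}$ share, and
\[
[x^{(j)},x^{(j')}]=[x_j,x_{j'}].
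\]
Thus each $s_i$ is a word of bounded length in $x,y$.

Let $v$ be a vector in a representation of $\bar G$, and put $\delta=\max(\|xv-v\|,\|yv-v\|)$. Call a subset of $G$ \emph{controlled} if each of its elements moves $v$ by $O(\delta)$. A product of boundedly many controlled sets is controlled.

The $s_i$ are controlled and have gap at least $\eps$ in $H$. So $v$ is within $O(\delta)$ of an $H$-invariant vector, and $H$ is controlled. Conjugating by powers of $y$ shows that all the groups $G_{i,i+1,i+2}$ with $1\le i\le M-2$ are controlled. These groups contain elements that exchange any two adjacent summands and preserve the rest. So every permutation of $V_1,\dots,V_M$ is induced by a controlled element fixing $V_0$. Moreover $y^{-1}G_{123}\,y$ contains $G_{012}$. Hence all the groups $G_{0ij}$ are controlled.

We claim that $\bar G$ is a product of boundedly many of the images of the $G_{0ij}$.

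In the classical case, choose a standard basis of $V$ compatible with the decomposition, and let $U,U^-$ be the corresponding opposite maximal unipotent subgroups. Then $\bar G$ is the image of $UU^-UU^-$, by \cite{GLMS}. Each of $U,U^-$ is the product of its root subgroups, taken in any order, and each root subgroup lies in some $G_{0ij}$. Grouping the root subgroups accordingly puts each of $U,U^-$ inside a product of at most $M^2$ groups $G_{0ij}$.

In the alternating case, every permutation is a product of two elements of order at most $2$. Each of these is a product of at most $M^2$ permutations supported in sets $V_0\cup V_i\cup V_j$. If the whole product is even, we can make every factor even by inserting two copies of a fixed transposition of $V_0$ between factors where necessary. This proves the claim.

Hence $\|gv-v\|=O(\delta)$ for all $g\in\bar G$. If the representation has no non-zero invariant vector, then the average of the vectors $gv$ is zero, and so $\|v\|=O(\delta)$. Thus the image of $(x,y)$ in $\bar G$ has gap bounded below by an absolute positive constant. This proves Theorem \ref{pairs}. \qed

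\end{document}
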